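\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Localization for long range operators]{Localization at any disorder and the Anderson transition for one-dimensional long range operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, without transfer matrices, that an arbitrarily weak random potential with a density of bounded variation localizes every operator on $\ell^2(\Z)$ whose hopping is $O(|n|^{-s})$ with $s>3/2$. If the hopping is itself random and centered, $s>1$ suffices. This is sharp: the power-law random band matrix on $\Z$ has pure point spectrum for $s>1$ and no eigenvalues for $1/2<s\le 1$, whatever its bandwidth.
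\end{abstract}
\maketitle

\section{Introduction}

One-dimensional random Schr\"odinger operators are localized at all energies, however weak the disorder \cite{GMP,KS}. The same is true on strips \cite{GM,KLS} and for random band matrices of a fixed width \cite{Sch,Dro}. The proofs rest on transfer matrices or on a block tridiagonal structure, so they need hopping of finite range.

Much less is known for the long range operators
\begin{equation}\label{toep}
(Hu)_n=\sum_{k\in\Z}a_{n-k}u_k+\lambda V_nu_n,\qquad a_{-n}=\overline{a_n},\quad |a_n|\le A_1\langle n\rangle^{-s},
\end{equation}
where $\langle n\rangle=1+|n|$. The basic result is due to Aizenman and Molchanov.

\begin{theorem}[\cite{AM}]
Let $s>1$ and let the $V_n$ be independent and uniform on $[-1,1]$. If $\lambda$ is large enough, then \eqref{toep} almost surely has pure point spectrum.
\end{theorem}

At arbitrary disorder, Simon and Spencer \cite{SS} used high potential barriers to exclude absolutely continuous spectrum for $s>4$ and unbounded potentials. Jak\v si\'c and Molchanov \cite{JM} proved pure point spectrum for $s>8$, under further assumptions on the model. To our knowledge these are the closest earlier results.

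The physics literature makes much stronger predictions. The resonance counting of Anderson \cite{And} and Levitov \cite{Lev} singles out the exponent $s=1$, and power-law localization was conjectured in \cite{YO}. Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS} studied Hermitian matrices with independent Gaussian entries of size $|x-y|^{-s}$. They predicted a transition at $s=1$ for every bandwidth, and their ensemble has become a standard model of the Anderson transition \cite{EM}. Rigorous lower bounds on its localization length are given in \cite{FYY}. For the non-random hopping $a_n=|n|^{-s}$ the predicted threshold is different: extended states at a band edge are expected at weak disorder when $s<3/2$ \cite{Rod}.

Our starting point is the work of Jitomirskaya and Liu \cite{JL}. They showed that, for exponentially decaying hopping, a single box with a decaying Green's function acts as a barrier, and that such boxes force the transport exponents to vanish. Related criteria in any dimension appear in \cite{ShS,Liu}. In the applications to long range operators, the good boxes come from a large coupling constant. Large coupling is also assumed in recent work on quasiperiodic operators with power-law hopping, such as \cite{CLSW}.

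This leaves two questions. Where do good boxes come from when there is neither a large parameter nor a Lyapunov exponent? And how slowly may the hopping decay before a box stops being a barrier? We address both for random potentials. We obtain localization at any disorder down to the two predicted thresholds, and we prove that the transition of \cite{MFDQS} occurs at $s=1$.

We consider $H=A+V$ on $\ell^2(\Z)$ under the following assumptions.
\begin{itemize}
\item[(V)] The $V_n$ are independent real random variables with a common bounded density $\rho$. We put $\varkappa=0$ if $\rho$ is a Cauchy density, $\varkappa=\frac12$ if $\rho$ is any other density of bounded variation, and $\varkappa=1$ otherwise.
\item[(A)] The matrix $A$ is Hermitian. Its entries $A(x,y)$, $x\le y$, are independent of each other and of $V$, and for some $\gamma,A_1>0$,
\[
|\E A(x,y)|\le A_1\langle x-y\rangle^{-1-\varkappa-\gamma},\qquad \Var A(x,y)\le A_1^2\langle x-y\rangle^{-2-2\gamma}.
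\]
\end{itemize}
The entries of $A$ may be constants. We assume neither translation invariance nor any relation between $A_1$ and the strength of the disorder. Almost surely $H$ is essentially self-adjoint on the compactly supported sequences; see the appendix.

Let $X$ be the position operator. As in \cite{JL}, the upper transport exponents are
\[
\beta^+_\phi(p)=\limsup_{T\to\infty}\frac{1}{p\ln T}\ln\Big(\frac2T\int_0^\infty e^{-2t/T}\big\||X|^{p/2}e^{-itH}\phi\big\|^2dt\Big).
\]
Our general result is the following.

\begin{theorem}\label{main}
Assume {\rm(V)} and {\rm(A)}.
\begin{enumerate}
\item Almost surely $H$ has simple pure point spectrum, and every eigenfunction satisfies $\|\langle X\rangle^q\psi\|<\infty$ for all $q<\gamma$.
\item Suppose also that $\E|V_0|^r<\infty$ for some $r>0$. There is $p_0=p_0(\gamma,r)>0$, with $p_0\to\infty$ as $\gamma\to\infty$, such that for $0<p<p_0$ and compactly supported $\phi$,
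\[
\E\sup_{t\in\R}\big\||X|^{p/2}e^{-itH}\phi\big\|^2<\infty .
\]
\end{enumerate}
\end{theorem}

It follows from a bound on the Green's function that is uniform in the energy.

\begin{theorem}\label{green}
Assume {\rm(V)} and {\rm(A)}, and let $0<q<b<\gamma$. For every $E\in\R$, the equation $(H-E)u=\delta_0$ almost surely has a solution $u\in\ell^2(\Z)$, which can be chosen so that
\[
\PP\big(\|\langle X\rangle^qu\|>M\big)\le CM^{-\nu},\qquad \nu=\frac{b(b-q)}{72(b+1)(b+4)},
\]
for all $M>0$. The constant $C$ depends only on $\rho,A_1,\gamma,b,q$.
\end{theorem}

For non-random hopping, Theorem \ref{main} immediately gives

\begin{corollary}\label{cor}
Let $H$ be given by \eqref{toep}, with $V$ as in {\rm(V)} and any real $\lambda\ne0$. Then $H$ almost surely has pure point spectrum in each of the following cases:
\begin{enumerate}
\item $s>2$;
\item $s>3/2$ and $\rho$ has bounded variation (for example, it is uniform or Gaussian);
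\item $s>1$ and $\rho$ is a Cauchy density.
\end{enumerate}
If $a_n$ decays faster than any power and $\E|V_0|^r<\infty$ for some $r>0$, then almost surely all moments of a compactly supported state stay bounded, so none of its transport exponents $\beta_\phi^+(p)$ is positive. All of this remains true if a bounded non-random potential is added to $H$.
\end{corollary}

We call $H$ a \emph{power-law random band matrix} with exponent $s>1/2$ if it is Hermitian and
\[
H(x,y)=a_{y-x}\,\omega_{xy}\quad(x\le y),\qquad A_1^{-1}\langle n\rangle^{-s}\le a_n\le A_1\langle n\rangle^{-s}.
\]
Here the $\omega_{xy}$ are independent standard Gaussians, real on the diagonal and either all real or all complex off it. The usual choice is $a_n^2=(1+(n/B)^{2s})^{-1}$, with an arbitrary bandwidth $B>0$. For $s\le1/2$ the rows are not square summable. Our main application is

\begin{theorem}\label{prbm}
Let $H$ be a power-law random band matrix. The following hold almost surely.
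\begin{enumerate}
\item If $s>1$, then $H$ has pure point spectrum. For every eigenfunction, $\|\langle X\rangle^q\psi\|<\infty$ if and only if $q<s-1$.
\item If $1/2<s\le1$, then $H$ has purely continuous spectrum.
\end{enumerate}
\end{theorem}

\begin{remark}
We have not optimized $p_0$, and we do not determine the type of the continuous spectrum in Theorem \ref{prbm}. Singular distributions of the potential are not covered. Neither is non-random hopping with $1<s\le3/2$, except in the Cauchy case.
\end{remark}

Two ideas drive the proof of localization. The first produces good boxes. By orthogonality of martingale increments, there is a stretch of sites whose potential has almost no effect on the conditional expectation of a certain bounded function of $G(x,x)$. This conditional expectation is analytic in the potential. It therefore changes little even when the potential on that stretch is made huge and imaginary. Thus we can use a high barrier, as in \cite{SS}, although no such barrier need occur in the model. The martingale plays a role similar to the one in Furstenberg's theory \cite{Fur}, and the analytic continuation a role similar to that of the Zariski closure in \cite{GM}.

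The second idea is to measure the hopping across a cut in a Birman--Schwinger normalization adapted to the ends of the intervals. In this normalization the hopping is Hilbert--Schmidt, with bounds that do not depend on the lengths of the intervals. This uniformity lets us use the first idea, which gives smallness with no useful rate.

We also use spectral averaging \cite{Weg,SW}, fractional moments and finite volume criteria in the spirit of \cite{AM,ASFH}, and the resolvent argument of \cite{JL} (in Lemma \ref{edge}). The absence of eigenvalues is an instance of the resonant delocalization of Aizenman and Warzel \cite{AW}. We replace their second moment estimate by a deterministic bound on the number of resonances.

\section{Proof of Theorem \ref{green}}

For a Schr\"odinger operator, cutting the line is a perturbation of rank two. In our setting the entries across a cut need not even be summable. We deal with this in Lemmas \ref{two} and \ref{T}. We then construct good boxes, deduce decay for the operator truncated to a band, and finally restore the long bonds one scale at a time.

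Fix $E\in\R$ and $0<q<b<\gamma$. The constants $C,c>0$ depend only on $\rho,A_1,\gamma,b,q$. All limits in probability are uniform in $E$ and in the law of $A$ subject to (A). In particular they are uniform under translations.

We write $\chi_\Lambda$ for the projection onto $\ell^2(\Lambda)$ and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Finite matrices are extended by zero. For finite $\Lambda$, let $H_\Lambda$ be the restriction of $H$ and let $G_\Lambda=(H_\Lambda-E)^{-1}$, which exists almost surely. The \emph{length} of the entry $A(x,y)$ is $|x-y|$. Let $A^{[W]}$ be the part of $A$ of length at most $W$, define $H^{[W]}=A^{[W]}+V$ and $G_\Lambda^{[W]}$ accordingly, and put
\[
A^{(k)}=A^{[2^{k+1}]}-A^{[2^k]},\qquad k\ge-1 .
\]

\begin{lemma}\label{avg}
Let $B$ be a non-random matrix on a finite set $\Lambda$, with $\im B$ negative definite. Then for nonempty $Y\subset\Lambda$,
\[
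\big\|\chi_Y\,\E\big[\im(B+V)^{-1}\big]\chi_Y\big\|\le C|Y|^{\varkappa}\ln(2|Y|).
\]
\end{lemma}

\begin{proof}
Let $N=|Y|$ and let $\phi$ be a unit vector supported in $Y$. Fix $V$ outside $Y$, and regard $f(v)=\im\langle\phi,(B+V)^{-1}\phi\rangle\ge0$ as a function of $v=V|_Y$. By the Schur complement formula, $\chi_Y(B+V)^{-1}\chi_Y=(\Xi+v)^{-1}$, where $\im\Xi<0$ and $\Xi$ does not depend on $v$. For a matrix $\Xi'$ with $\im\Xi'<0$ one has $\int_\R\im(\Xi'+t)^{-1}dt=\pi$. Conjugating by a diagonal matrix, we get for every $d\in(0,\infty)^Y$,
\begin{equation}\label{line}
\int_\R f(v+td)\,dt=\pi\sum_{x\in Y}|\phi_x|^2/d_x .
\end{equation}
For $N=1$ this gives $\E f\le\pi\|\rho\|_\infty$. The norm of a positive matrix is at most its trace, so the case $\varkappa=1$ follows.

For the Cauchy density with center $v_0$ and width $\lambda$, the Poisson formula gives Lloyd's identity $\E(B+V)^{-1}=(B+v_0-i\lambda)^{-1}$ \cite{Llo}. This matrix has norm at most $1/\lambda$, which is the case $\varkappa=0$.

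For $\varkappa=\frac12$, consider first a product $p(v)=\prod_{x\in Y}\rho_x(v_x)$ of probability densities of the form
\begin{equation}\label{bump}
\rho_x=\theta_x^2,\qquad \theta_x\in C_c^\infty(\R),\qquad \int(\theta_x')^2\le Cd_x^{-2}.
\end{equation}
Let $\partial_d=\sum_x d_x\partial_{v_x}$. Under $p$, the variables $d_x\rho_x'/\rho_x$ are independent and centered, with bounded variances. Hence $\int|\partial_dp|\le C\sqrt N$. Since $p(v)\le\int|\partial_dp(v+td)|\,dt$, Fubini's theorem and \eqref{line} give
\begin{equation}\label{smooth}
\int fp\le C\sqrt N\sum_{x\in Y}|\phi_x|^2/d_x .
\end{equation}

Let $J$ be a bounded real interval. Take a smooth partition of unity that is refined dyadically toward the ends of $J$, down to the scale $|J|/N$. This gives at most $C\ln(2N)$ functions $\theta_j\in C_c^\infty$ such that
\[
\chi_J\le\sum_j\theta_j^2,\qquad \sum_j\int\theta_j^2\le(1+1/N)|J|,\qquad \int(\theta_j')^2\le C/d_j,
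\]
where $d_j=\int\theta_j^2$. Each $\theta_j^2/d_j$ satisfies \eqref{bump}.

By the coarea formula, for almost every $h>0$ the set $\{\rho>h\}$ is, up to a null set, a union of $n(h)$ intervals, and $\int n(h)\,dh<\infty$. Apply the preceding construction to each interval and integrate in $h$. We obtain $\rho\le\int\rho_\omega\,d\sigma(\omega)$, where $\rho_\omega$ satisfies \eqref{bump} with some $d_\omega$, the measure $\sigma$ has mass at most $1+1/N$, and $\int d_\omega^{-1}d\sigma\le C\ln(2N)$. Integrating \eqref{smooth} against $\sigma^{\otimes N}$ gives $\E f\le C\sqrt N\ln(2N)$.
\end{proof}

We record a weighted Wegner estimate. Let $B$ be a Hermitian matrix independent of $V$, and let $w\ge0$ be a non-random diagonal matrix. Then
\begin{equation}\label{wegner}
\PP\big(\|w(B+V)^{-1}w\|>M\big)\le CM^{-1}\tr w^2 .
\end{equation}
To see this, we may assume $w>0$. For $g=w(B+V)^{-1}w$ and $\eta>0$ we have
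\begin{equation}\label{geta}
(g^{-1}-i\eta)^{-1}=w(B+V-i\eta w^2)^{-1}w .
\end{equation}
If $\|g\|>M$ and $\eta=1/M$, the imaginary part of the left side has trace at least $M/2$. By Lemma \ref{avg}, the expectation of this trace is at most $C\tr w^2$, which proves \eqref{wegner}. In particular,
\begin{equation}\label{entry}
\PP(|G_\Lambda(x,y)|>M)\le C/M .
\end{equation}

For a finite interval $I\subset\Z$ define the following matrices on $I$:
\begin{gather*}
w_I(x)=\frac1{\dist(x,\Z\setminus I)},\qquad g_I=w_IG_Iw_I,\qquad S_I=\operatorname{sgn}g_I,\\
R_I=w_I^{-1}|g_I|^{1/2},\qquad P_I=\int_1^\infty\im(H_I-E-i\eta w_I^2)^{-1}\frac{d\eta}\eta .
\end{gather*}
They depend only on $H_I$, and $G_I=R_IS_IR_I^*$. Put $\zeta_I=1+\|g_I\|$. By \eqref{geta},
\[
w_IP_Iw_I=|g_I|\arctan(|g_I|^{-1})\ge|g_I|/\zeta_I.
\]
Since $\tr w_I^2\le4$, we conclude that
\begin{equation}\label{RP}
R_IR_I^*\le\zeta_IP_I,\qquad \|w_IR_I\|^2\le\zeta_I,\qquad \PP(\zeta_I>M)\le C/M .
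\end{equation}

For $\ell\ge1$ let $Y_I=\{x\in I:\dist(x,\Z\setminus I)\le\ell\}$. By \eqref{geta}, the compression of $\im(H_I-E-i\eta w_I^2)^{-1}$ to $Y_I$ is at most $\ell^2/\eta$. Use this for $\eta>\ell^2$, and Lemma \ref{avg} for $\eta\le\ell^2$. This gives
\begin{equation}\label{EP}
\|\chi_{Y_I}(\E P_I)\chi_{Y_I}\|\le C\ell^\varkappa\ln^2(2\ell),\qquad \E P_I(x,x)\le C\ln(2\ell)\quad(x\in Y_I).
\end{equation}

\begin{lemma}\label{two}
For disjoint finite intervals $I,J$ and $k\ge-1$,
\[
\E\big\|P_I^{1/2}A^{(k)}P_J^{1/2}\big\|_2^2\le C\,2^{-2bk}\min(1,2^{-k}|J|).
\]
\end{lemma}

\begin{proof}
Let $\ell=2^{k+1}$ and $B=\chi_IA^{(k)}\chi_J$. The matrices $P_I$, $P_J$ and $B$ are independent, and so are the entries of $B$. Hence the left side equals
\[
\tr\big(\E P_I\,\E B\,\E P_J\,\E B^*\big)+\sum_{x,y}\Var B(x,y)\,\E P_I(x,x)\,\E P_J(y,y).
\]
The matrix $B$ is supported in $Y_I\times Y_J$, a set with at most $4\ell\min(\ell,|J|)$ elements. By (A) and \eqref{EP}, each of the two terms is at most $C\ell^{-2-2\gamma}\ln^4(2\ell)\cdot\ell\min(\ell,|J|)$. Since $b<\gamma$, the lemma follows.
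\end{proof}

Now let $\Lambda$ be the union of disjoint finite intervals $I_1,\dots,I_m$, which we call blocks. Denote by $w,R,S,P$ the direct sums over the blocks of the matrices defined above, and let $\zeta=\max_j\zeta_{I_j}$. Let $W$ be either $\infty$ or a power of two with $W\ge\max_j|I_j|$. Then $H_\Lambda^{[W]}=\bigoplus_jH_{I_j}+\Gamma$, where $\Gamma$ joins different blocks, and
\begin{equation}\label{BS}
G_\Lambda^{[W]}=RTR^*,\qquad T=(S+R^*\Gamma R)^{-1}.
\end{equation}
Put
\[
Z=\sum_{i\ne j}\sum_{k\ge-1}2^{bk/2}\big\|P_{I_i}^{1/2}A^{(k)}P_{I_j}^{1/2}\big\|_2 .
\]
Lemma \ref{two} and (A) give
\begin{equation}\label{ZG}
\E Z\le Cm^2,\qquad \E\|\Gamma\|_2^2\le Cm\sum_{n\ge1}n^{-1-2\gamma}\le Cm .
\end{equation}
For $\ell\in\{1,2,4,\dots\}$ split $\Gamma=\Gamma_{\le\ell}+\Gamma_{>\ell}$ according to length. By \eqref{RP} and the definition of $w$,
\begin{equation}\label{split}
\begin{gathered}
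\|R^*\Gamma_{>\ell}R\|\le\zeta Z\ell^{-b/2},\qquad \|R^*\Gamma R\|\le C\zeta Z,\\
\|w^{-1}\Gamma_{\le\ell}w^{-1}\|\le\ell^2\|\Gamma\|_2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{T}
With $\tau=b/(4b+16)$, we have $\PP(\|T\|>M)\le Cm^2M^{-\tau}$.
\end{lemma}

\begin{proof}
Let $y\ge1$. By \eqref{wegner}, \eqref{RP} and \eqref{ZG}, outside an event of probability $Cm^2/y$, each of $\zeta$, $Z$, $\|\Gamma\|_2$ and $\|wG_\Lambda^{[W]}w\|$ is at most $y$. Choose a power of two $\ell\le Cy^{4/b}$ with $y^2\ell^{-b/2}\le\frac12$. Since $S$ is unitary, $T_0=(S+R^*\Gamma_{>\ell}R)^{-1}$ has norm at most $2$. Two applications of the resolvent identity give
\[
T=T_0-T_0R^*\Gamma_{\le\ell}RT_0+T_0R^*\Gamma_{\le\ell}G_\Lambda^{[W]}\Gamma_{\le\ell}RT_0 .
\]
By \eqref{RP} and \eqref{split}, $\|T\|\le2+4\ell^2y^2+4\ell^4y^4\le Cy^{1/\tau}$.
\end{proof}

The next lemma supplies the good boxes.

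\begin{lemma}\label{barrier}
Fix $\ell\ge1$. Let $\Lambda$ be an interval, let $x$ be one of its first $\ell$ sites, and let $y$ be one of its last $\ell$ sites. Then $G_\Lambda(x,y)\to0$ in probability as $|\Lambda|\to\infty$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ starts at $1$. Given $\varepsilon\in(0,1)$, we will choose a power of two $K\ge\ell$, then $N$, then $n$. We assume $|\Lambda|>(n+1)K+\ell$.

Let $\mathfrak c(z)=(z-i)/(z+i)$. On the closed upper half-plane, $\mathfrak c$ is $2$-Lipschitz and $|\mathfrak c|\le1$. Put $F=\mathfrak c(G_\Lambda(x,x))$, so that $|F|=1$. Let $\mathcal F_k$ be generated by the entries of $A$ and $V$ in $[1,kK]$, and let $F_k=\E[F|\mathcal F_k]$. Martingale increments are orthogonal, so there is a non-random $k\in[1,n]$ with
\begin{equation}\label{incr}
\E|F_{k+1}-F_k|^2\le1/n .
\end{equation}
Write $\Lambda=I\cup\Delta\cup J$, where $I=[1,kK]$, $\Delta=(kK,(k+1)K]$, and $J$ is the rest.

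\smallskip
\emph{Step 1: continuation in the potential.} Let $G^\circ=G_{I\cup J}$ and $\varphi=\chi_\Delta AG^\circ\delta_x$. If $V|_\Delta$ is replaced by $v$, then by the Schur complement formula $G_\Lambda(x,x)$ becomes
\begin{equation}\label{schur}
G^\circ(x,x)+\langle\varphi,(\Xi+v)^{-1}\varphi\rangle .
\end{equation}
Here $\Xi$ is Hermitian, and $G^\circ,\varphi,\Xi$ do not depend on $V|_\Delta$. Let $F(v)$ be the image of \eqref{schur} under $\mathfrak c$. On the product of $K$ lower half-planes, $F(v)$ is holomorphic and bounded by $1$. Also $F(v-i\eta\one)\to F(v)$ as $\eta\downarrow0$ for almost every real $v$, where $\one=(1,\dots,1)$.

Let $h(v)=\E[F(v)|\mathcal F_k]$, defined by integrating out the remaining variables. By Fubini's theorem and dominated convergence, $h$ almost surely has the same three properties. Moreover $h(V|_\Delta)=\E[F_{k+1}\,|\,\mathcal F_k,V|_\Delta]$. Thus, by \eqref{incr}, the function $f=(h-F_k)/2$ satisfies
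\begin{equation}\label{fsmall}
|f|\le1,\qquad \E\int|f|\,d\rho^{\otimes K}\le n^{-1/2}.
\end{equation}

Let $\omega_N$ be the harmonic measure of the lower half-plane at $-iN$. Fix a bounded set of positive measure on which $\rho$ is bounded away from zero, and let $\sigma$ be normalized Lebesgue measure on it. Then $\sigma\le C\rho$, and $\omega_N^{\otimes K}\ge\vartheta\sigma^{\otimes K}$ for some $\vartheta=\vartheta(K,N)\in(0,1)$. We use subharmonicity in each variable, then $\ln|f|\le0$, then Jensen's inequality:
\[
\ln|f(-iN\one)|\le\int\ln|f|\,d\omega_N^{\otimes K}\le\vartheta\int\ln|f|\,d\sigma^{\otimes K}\le\vartheta\ln\Big(C^K\!\int|f|\,d\rho^{\otimes K}\Big).
\]
To justify the use of boundary values, apply this to $f(\cdot-i\eta\one)$ and let $\eta\downarrow0$ in the two outer terms. With \eqref{fsmall} we obtain
\begin{equation}\label{cont}
\E|h(-iN\one)-F_k|\le2\big(C^Kn^{-1/2}\big)^\vartheta .
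\end{equation}

\smallskip
\emph{Step 2: the imaginary potential is a barrier.} At $v=-iN\one$, the second term of \eqref{schur} is at most $\|\varphi\|^2/N$ in modulus. Fix $r\in(\frac1{1+\gamma},1)$. The matrix $G^\circ$ is independent of the rows of $A$ in $\Delta$. So (A) and \eqref{entry} give
\[
\E\|\varphi\|^r\le\sum_{z\in\Delta}\sum_{z'\in I\cup J}\E|A(z,z')|^r\,\E|G^\circ(z',x)|^r\le CK .
\]
Next apply \eqref{BS} to the two blocks $I,J$, with $W=\infty$. All entries joining them have length greater than $K$, and $\|R^*\delta_x\|^2\le\ell^2\zeta$. By \eqref{split}, if $\zeta ZK^{-b/2}\le\frac12$, then
\[
|G^\circ(x,x)-G_I(x,x)|\le\|T-S\|\,\|R^*\delta_x\|^2\le2\ell^2\zeta^2ZK^{-b/2}.
\]
We can therefore choose $K$, and then $N$, so that
\[
\E|F(-iN\one)-\mathfrak c(G_I(x,x))|\le\varepsilon/2.
\]
These choices do not depend on $n$, $k$ or $\Lambda$. Since $G_I(x,x)$ is $\mathcal F_k$-measurable, the same bound holds with $h(-iN\one)$ in place of $F(-iN\one)$.

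Finally choose $n$ so that the right side of \eqref{cont} is at most $\varepsilon/2$. As $G_I(x,x)$ is real, $|\mathfrak c(G_I(x,x))|=1$. Hence $\E|F_k|\ge1-\varepsilon$, and
\begin{equation}\label{determined}
\E|F-F_k|^2=1-\E|F_k|^2\le2\varepsilon .
\end{equation}

\smallskip
\emph{Step 3: resampling.} Replace $V_y$ by an independent copy $V_y'$, and mark the resulting quantities by a prime. Since $y\notin I$, \eqref{determined} gives $\E|F-F'|^2\le8\varepsilon$. Thus $F-F'\to0$ in probability as $|\Lambda|\to\infty$. By the resolvent identity,
\[
|F-F'|=\frac{2\,|V_y-V_y'|\,|G_\Lambda(x,y)|\,|G'_\Lambda(x,y)|}{|G_\Lambda(x,x)+i|\,|G'_\Lambda(x,x)+i|}.
\]
The denominator is bounded in probability by \eqref{entry}, and $V_y-V_y'$ has a fixed continuous distribution. So $G_\Lambda(x,y)G_\Lambda'(x,y)\to0$ in probability. Given all variables other than $V_y$ and $V_y'$, the two factors are independent and identically distributed. Therefore, for every $\delta>0$,
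\[
\PP(|G_\Lambda(x,y)|>\delta)^2\le\PP\big(|G_\Lambda(x,y)G_\Lambda'(x,y)|>\delta^2\big)\to0 .\qedhere
\]
\end{proof}

In the next two lemmas $W$ is a power of two and the blocks are $I_j=(jW,(j+1)W]$. The matrix $A^{[W]}$ joins a block only to itself and to its two neighbors. Consider $N\ge3$ consecutive blocks $I_j,\dots,I_{j+N-1}$, and let $\Lambda_0$ be the union of the $N-2$ inner ones. We define the \emph{transmission} of these blocks by
\[
\Theta=\big\|R_{I_j}^*A^{[W]}G_{\Lambda_0}^{[W]}A^{[W]}R_{I_{j+N-1}}\big\| .
\]
It depends only on the restriction of $H$ to these $N$ blocks. Put $t=\tau/10$.

\begin{lemma}\label{double}
There is $W_0$ such that $\E\Theta^t\le\exp(-(3/2)^n)$ whenever $W\ge W_0$ and $N=3\cdot2^n$, $n\ge0$.
\end{lemma}

\begin{proof}
By \eqref{BS} and \eqref{split}, $\Theta\le C(\zeta Z)^2\|T\|$, where $T$ corresponds to $\Lambda_0$. Since $\tau<\frac14$, H\"older's inequality, \eqref{RP}, \eqref{ZG} and Lemma \ref{T} give
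\begin{equation}\label{apriori}
\E\|T\|^{8t}\le CN^2,\qquad \E\Theta^{2t}\le CN^2 .
\end{equation}
Let $e_n$ be the supremum of $\E\Theta^t$ over all groups of $3\cdot2^n$ consecutive blocks.

First let $N=3$, so that $G_{\Lambda_0}^{[W]}=G_{\Lambda_0}=R_{\Lambda_0}S_{\Lambda_0}R_{\Lambda_0}^*$. Split both factors $A^{[W]}$ at length $\ell$. By \eqref{split},
\[
\Theta\le C(\zeta Z)^2\ell^{-b/2}+\zeta\ell^4\|\Gamma\|_2^2\sum_{x,y}|G_{\Lambda_0}(x,y)|,
\]
where $x$ runs over the first $\ell$ sites of $\Lambda_0$ and $y$ over the last $\ell$. Let $W\to\infty$ and then $\ell\to\infty$. By Lemma \ref{barrier}, $\Theta\to0$ in probability. By \eqref{apriori}, it follows that $e_0\to0$ as $W\to\infty$.

Now consider $2N$ blocks, say $I_0,\dots,I_{2N-1}$, with inner part $\Lambda_0$. Let $\Lambda'$ and $\Lambda''$ be the inner parts of the first $N$ and of the last $N$ blocks. Two applications of the resolvent identity give
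\[
\chi_{\Lambda'}G_{\Lambda_0}^{[W]}\chi_{\Lambda''}=G_{\Lambda'}^{[W]}A^{[W]}\chi_{I_{N-1}}G_{\Lambda_0}^{[W]}\chi_{I_N}A^{[W]}G_{\Lambda''}^{[W]} .
\]
Inserting \eqref{BS} in the middle, we get $\Theta\le\Theta'\,\|T\|\,\Theta''$. The transmissions $\Theta'$ and $\Theta''$ of the two halves are independent. By H\"older's inequality,
\[
\E\Theta^t\le\big(\E\|T\|^{8t}\big)^{1/8}\big(\E(\Theta')^{8t/7}\,\E(\Theta'')^{8t/7}\big)^{7/8}.
\]
Also $\E(\Theta')^{8t/7}\le(\E(\Theta')^{t})^{6/7}(\E(\Theta')^{2t})^{1/7}$, and likewise for $\Theta''$. With \eqref{apriori}, this gives $e_{n+1}\le C_14^ne_n^{3/2}$, where $C_1\ge1$ does not depend on $W$. Thus $\tilde e_n=(16C_1)^216^ne_n$ satisfies $\tilde e_{n+1}\le\tilde e_n^{3/2}$. It remains to choose $W_0$ so that $\tilde e_0\le\exp(-1)$ for $W\ge W_0$.
\end{proof}

\begin{lemma}\label{edge}
Let $W\ge W_0$, $m\ge3$ and $\Lambda=(-mW,mW]$. Then
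\[
\E\big\|(1-\chi_\Lambda)A^{[W]}G_\Lambda^{[W]}\delta_0\big\|^{t/5}\le C(mW)^Ce^{-c\sqrt m}.
\]
\end{lemma}

\begin{proof}
Choose $N=3\cdot2^n\in(m/2,m]$. Let $\Lambda_0$ be the inner part of $I_0,\dots,I_{N-1}$, and let $\Theta$ be the transmission of these blocks. Let $\Lambda_-$ and $\Lambda_+$ be the parts of $\Lambda$ to the left and to the right of $\Lambda_0$. Then $0\in\Lambda_-$, and the last block of $\Lambda$ lies in $\Lambda_+$. Apply the resolvent identity at the right end of $\Lambda_0$ and then at its left end. Omitting the superscript $[W]$, we get
\[
\chi_{\Lambda_-}G_\Lambda\chi_{\Lambda_+}=\chi_{\Lambda_-}G_{\Lambda_-\cup\Lambda_0}\chi_{\Lambda_-}\,AG_{\Lambda_0}A\,\chi_{\Lambda_+}G_\Lambda\chi_{\Lambda_+}.
\]
Let $T'$ and $T$ correspond to $\Lambda_-\cup\Lambda_0$ and $\Lambda$ in \eqref{BS}. Since $\|R\|^2\le W^2\zeta$, the norm of $G_\Lambda\delta_0$ on the last block is at most $W^2\zeta\|T'\|\,\Theta\,\|T\|$. The first block is treated in the same way, using $I_{-N},\dots,I_{-1}$.

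Only these two blocks are joined to $\Z\setminus\Lambda$, and $\E\|(1-\chi_\Lambda)A\chi_\Lambda\|_2^2\le C$. Now apply H\"older's inequality to the five random factors. The claim follows from \eqref{RP} and Lemmas \ref{T} and \ref{double}, because $(3/2)^n\ge c\sqrt m$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{green}]
Let $\varepsilon=(b-q)/6$ and $\varepsilon'=\min(\varepsilon\tau/4,\varepsilon/q)$. For $k\ge1$ put
\begin{gather*}
W_k=2^k,\qquad y_k=W_k^\varepsilon,\qquad m_k=\lceil W_k^{\varepsilon'}\rceil,\\
\Lambda_k=(-m_kW_k,m_kW_k],\qquad u_k=G_{\Lambda_k}^{[W_k]}\delta_0 .
\end{gather*}
Divide $\Lambda_k$ into $4m_k$ blocks of length $W_{k-1}=W_k/2$. Let $R_k,P_k,T_k,\zeta_k$ be the associated quantities, so that $G_{\Lambda_k}^{[W_k]}=R_kT_kR_k^*$. Applying $H_{\Lambda_k}^{[W_k]}-E$ to $u_{k-1}$, we find
\begin{equation}\label{step}
u_k-u_{k-1}=-R_kT_kR_k^*\big(A^{(k-1)}u_{k-1}+r_k\big),
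\end{equation}
where $r_k=(1-\chi_{\Lambda_{k-1}})A^{[W_{k-1}]}u_{k-1}$.

Call the scale $k$ \emph{good} if
\begin{gather}
\|T_k\|\le y_k,\qquad \zeta_k\le y_k,\qquad \tr P_k\le y_kW_k,\qquad \|r_k\|\le W_k^{-b-1},\label{good1}\\
\big\|P_k^{1/2}A^{(k-1)}P_j^{1/2}\big\|_2\le y_kW_k^{-b}(W_j/W_k)^{1/2}\qquad(1\le j<k).\label{good2}
\end{gather}
To estimate the probability of \eqref{good2}, let $I$ be a block of scale $k$ and $J$ a block of scale $j<k$. Either $J\subset I$, or $I$ and $J$ are disjoint. In the first case $\chi_IA^{(k-1)}\chi_J=0$, since the entries of $A^{(k-1)}$ have length greater than $|I|$. In the second case Lemma \ref{two} applies. So the square of the left side of \eqref{good2} has expectation at most $Cm_k^2W_k^{-2b}W_j/W_k$.

The four conditions in \eqref{good1} are controlled by Lemma \ref{T}, \eqref{RP}, \eqref{EP} and Lemma \ref{edge}, respectively. Altogether, for large $k$,
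\begin{equation}\label{prob}
\PP(k\text{ is not good})\le Ckm_k^2y_k^{-\tau}\le CW_k^{-\varepsilon\tau/3}.
\end{equation}

Suppose that all scales $k\ge k_0$ are good. Write $u_{k_0}=R_{k_0}\xi_{k_0}$, and $u_k-u_{k-1}=R_k\xi_k$ for $k>k_0$. Put $f_k=W_k^{1/2}\|\xi_k\|$. By \eqref{RP}, \eqref{good1} and \eqref{good2},
\[
\|R_k\|\le y_kW_k^{1/2},\qquad \|R_k^*A^{(k-1)}R_j\|\le y_k^2W_k^{-b}(W_j/W_k)^{1/2}\quad(k_0\le j<k).
\]
Since $\xi_{k_0}=T_{k_0}R_{k_0}^*\delta_0$, we have $f_{k_0}\le W_{k_0}^{1+2\varepsilon}$. Inserting $u_{k-1}=\sum_{k_0\le j<k}R_j\xi_j$ in \eqref{step} gives
\[
f_k\le W_k^{3\varepsilon-b}\Big(1+\sum_{k_0\le j<k}f_j\Big),\qquad k>k_0 .
\]
The product $\prod_k(1+W_k^{3\varepsilon-b})$ converges, so $1+\sum_jf_j\le CW_{k_0}^{1+2\varepsilon}$. Now $\|R_k\xi_k\|\le y_kf_k$, and $\langle x\rangle^q\le CW_k^{q+\varepsilon}$ on $\Lambda_k$. Hence, for $k>k_0$,
\[
\|\langle X\rangle^qu_{k_0}\|\le CW_{k_0}^{1+q+4\varepsilon},\qquad \|\langle X\rangle^q(u_k-u_{k-1})\|\le CW_k^{-\varepsilon}W_{k_0}^{1+2\varepsilon}.
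\]
Thus $u_k$ converges in $\ell^2$ to a vector $u$ with $\|\langle X\rangle^qu\|\le CW_{k_0}^{1+b}$.

Each row of $H_{\Lambda_k}^{[W_k]}$ converges in $\ell^2$ to the corresponding row of $H$. Therefore $(H-E)u=\delta_0$ holds pointwise. By essential self-adjointness, $u$ lies in the domain of $H$.

By \eqref{prob}, all scales $k\ge k_0$ are good outside an event of probability $CW_{k_0}^{-\varepsilon\tau/3}$. The sequence $u_k$ does not depend on $k_0$. So $u$ exists almost surely, and the asserted tail bound holds with $\nu=\varepsilon\tau/(3(1+b))$, which is the stated value.
\end{proof}

\section{Proof of Theorem \ref{main}}

We use two results of Simon and Wolff \cite{SW}. Let $H_0$ be self-adjoint, and let $\mu_v$ be the spectral measure of $H_0+v\chi_{\{0\}}$ and $\delta_0$. First, $\int_\R\mu_v\,dv$ is Lebesgue measure. Second, if $\int(E'-E)^{-2}d\mu_0(E')<\infty$ for almost every $E$, then $\mu_v$ is pure point for almost every $v$. This integral is finite exactly when $\delta_0$ lies in the range of $H_0-E$.

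Let $\mu$ be the spectral measure of $H$ and $\delta_0$. If $E$ is not an eigenvalue of $H$, let $u^x(E)$ be the unique $\ell^2$ solution of $(H-E)u=\delta_x$, when there is one. It equals $\lim_{\eta\downarrow0}(H-E-i\eta)^{-1}\delta_x$, so it is jointly measurable in $E$ and $H$. By Fubini's theorem, almost every $E$ is almost surely not an eigenvalue.

The next lemma uses only that $V_0$ has a bounded density and is independent of the other variables.

\begin{lemma}\label{transfer}
Almost surely every atom $E$ of $\mu$ is a simple eigenvalue of $H$. Let $\psi_E$ be a normalized eigenfunction. If $f(E,\psi)\ge0$ is a Borel function that is invariant under multiplication of $\psi$ by nonzero scalars, then
\[
\E\sum_E\mu(\{E\})f(E,\psi_E)\le\|\rho\|_\infty\int_\R\E f(E,u^0(E))\,dE .
\]
Here $f(E,u^0(E))$ is read as $0$ when $u^0(E)$ does not exist.
\end{lemma}

\begin{proof}
Let $\tilde H$ be obtained from $H$ by replacing $V_0$ with an independent copy $\tilde V_0$. Condition on all variables except $V_0$. The conditional expectation of $\mu$ is then at most $\|\rho\|_\infty\,dE$. In particular, almost surely no atom of $\mu$ is an eigenvalue of $\tilde H$.

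If $E$ is an atom, there is an eigenfunction $\psi$ with $\psi(0)\ne0$. Any such $\psi$ satisfies $(\tilde H-E)\psi=(\tilde V_0-V_0)\psi(0)\delta_0$, so it is a multiple of $\tilde u^0(E)$. Hence the eigenspace is one-dimensional. The sum in the lemma is at most $\int f(E,\tilde u^0(E))\,d\mu(E)$. The integrand does not depend on $V_0$, and the inequality follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
The assumptions are translation invariant, so whatever we prove for $\delta_0$ holds for every $\delta_x$.

(1) By Theorem \ref{green} and Fubini's theorem, almost surely $\delta_0$ lies in the range of $H-E$ for almost every $E$. By the Simon--Wolff criterion, $\mu$ is almost surely pure point. Apply Lemma \ref{transfer} to the indicator function of $\{\|\langle X\rangle^q\psi\|=\infty\}$, for a sequence $q\uparrow\gamma$. By Theorem \ref{green} the right side vanishes. Every eigenvalue is an atom of the spectral measure of some $\delta_x$, so (1) follows.

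(2) We may assume $r\le1$. Take $b=\gamma/2$ and $q=\gamma/4$ in Theorem \ref{green}, and put $\nu_1=\min(\nu,r)$. Let $\chi_{>L}$ be the projection onto $\{|x|>L\}$, where $L\ge1$, and let
\[
f_L(\psi)=\|\chi_{>L}\psi\|^2/\|\psi\|^2,\qquad \Phi_L=\sum_E\mu(\{E\})f_L(\psi_E).
\]
For $u=u^0(E)$ we have $1\le\|(H-E)\delta_0\|\,\|u\|$. Therefore
\[
f_L(u)\le\min\big(1,\ L^{-2q}\|\langle X\rangle^qu\|^2\|(H-E)\delta_0\|^2\big).
\]
Also $\PP(\|H\delta_0\|>M)\le CM^{-r}$, where $C$ may now depend on $r$. Use this bound and Theorem \ref{green} with $M=L^{q/4}$. We get $\E f_L(u^0(E))\le CL^{-q\nu_1/4}$ for $|E|\le L^{q/4}$.

For large energies, Chebyshev's inequality gives
\[
\E\mu(\{|E|>M^2\})\le\PP(\|H\delta_0\|>M)+M^{-2}\le CM^{-r}\qquad(M\ge1).
\]
Take $M=L^{q\nu_1/12}$ and apply Lemma \ref{transfer} on $|E|\le M^2$. This yields
\begin{equation}\label{Phi}
\E\Phi_L\le CM^{-r}+CM^2L^{-q\nu_1/4}\le CL^{-\delta},\qquad \delta=qr\nu_1/12 .
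\end{equation}

Expand $e^{-itH}\delta_0=\sum_Ee^{-itE}\overline{\psi_E(0)}\,\psi_E$, and let $n\ge1$. By orthonormality, at most $4n+2$ of the $\psi_E$ satisfy $f_n(\psi_E)\le\frac12$. We bound their contribution by the Cauchy--Schwarz inequality. The sum of the other terms has squared norm at most $2\Phi_n$. Hence
\[
\sup_t\|\chi_{>L}e^{-itH}\delta_0\|^2\le2(4n+2)\Phi_L+4\Phi_n .
\]
Take $n=\lceil L^{\delta/(1+\delta)}\rceil$. By \eqref{Phi}, the expectation of the left side is at most $CL^{-p_0}$, where $p_0=\delta^2/(1+\delta)$. Summing over dyadic $L$ proves the moment bound for $p<p_0$ and $\phi=\delta_0$, and hence for every compactly supported $\phi$. Finally, $\nu\to1/144$ as $\gamma\to\infty$, so $p_0\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{prbm}}

Let $V$ be the diagonal part of $H$ and $A$ its off-diagonal part. If $s>1$, then (V) and (A) hold with $\gamma=s-1$. Theorem \ref{main} gives pure point spectrum and $\|\langle X\rangle^q\psi\|<\infty$ for $q<s-1$.

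From now on $s>1/2$ and $q=\max(0,s-1)$, so that
\begin{equation}\label{div}
\sum_{x\ge1}\langle x\rangle^qa_x=\infty .
\end{equation}
Both remaining assertions follow if we show that almost surely no eigenfunction has $\|\langle X\rangle^q\psi\|<\infty$. By Lemma \ref{transfer} and translation invariance, it suffices to show that for almost every $E$,
\begin{equation}\label{goal}
\PP\big(u^0(E)\text{ exists},\ u^0(E)(0)\ne0,\ \|\langle X\rangle^qu^0(E)\|<\infty\big)=0 .
\end{equation}

Let $H^{(x)}$ be the restriction of the matrix $H$ to $\Z\setminus\{x\}$. It is essentially self-adjoint, because deleting one row and one column is a bounded perturbation. Fix an $E$ that is almost surely not an eigenvalue of $H$ or of any $H^{(x)}$. Almost every $E$ has this property. We drop $E$ from the notation.

Suppose that \eqref{goal} fails. For $M\ge1$ let
\[
\Omega_x=\big\{u^x\text{ exists},\ \|\langle X-x\rangle^qu^x\|\le M,\ |u^x(x)|\ge1/M,\ |V_x|\le M\big\}.
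\]
Fix $M$ so large that $\PP(\Omega_0)>0$. The event $\Omega_x$ is a translate of $\Omega_0$. The half-rows $(H(x,x+n))_{n\ge0}$, $x\in\Z$, are independent and identically distributed, so translation is mixing. Hence there is $c_0>0$ such that
\begin{equation}\label{mix}
\PP(\Omega_0\cap\Omega_x)\ge2c_0\qquad\text{for all large }x .
\end{equation}
On $\Omega_x$, the number $g=u^x(x)=\langle(H-E)u^x,u^x\rangle$ is real, and $1/M\le|g|\le M$.

\begin{lemma}\label{lower}
There is $\varepsilon>0$ such that for all large $x$,
\[
\PP\big(\Omega_0\cap\Omega_x\cap\{|u^0(x)|>\varepsilon a_x\}\big)\ge c_0 .
\]
\end{lemma}

\begin{proof}
On $\Omega_0\cap\Omega_x$ put $\hat u=u^0-g^{-1}u^0(x)u^x$. Then $\hat u(x)=0$, and
\[
(H^{(x)}-E)\hat u=\delta_0,\qquad \sum_{y\ne x}H(x,y)\hat u(y)=-u^0(x)/g .
\]
Suppose that $|u^0(x)|\le\varepsilon a_x$.If $\varepsilon$ is small, then $|\hat u(0)|\ge1/M-\varepsilon a_xM^2\ge1/(2M)$. Consequently
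\begin{equation}\label{small}
\hat u(0)\ne0,\qquad \Big|\sum_{y\ne x}H(x,y)\hat u(y)\Big|\le2\varepsilon M^2a_x|\hat u(0)| .
\end{equation}
Now define $\hat u$ on the whole probability space as the unique solution of $(H^{(x)}-E)\hat u=\delta_0$, or as zero if there is none. It does not depend on $H(x,0)$, which is Gaussian with variance $a_x^2$. Conditioning on all the other entries, we see that \eqref{small} has probability at most $C\varepsilon M^2$. Choose $\varepsilon$ so that this is less than $c_0$, and use \eqref{mix}.
\end{proof}

Let $M'=M+2M^2(1+M)$, and call the site $x$ \emph{resonant} if
\[
u^0\text{ exists},\qquad \|\langle X\rangle^qu^0\|\le M',\qquad \langle x\rangle^q|u^0(x)|\ge1 .
\]
By definition, there are never more than $(M')^2$ resonant sites. Hence
\begin{equation}\label{count}
\sum_x\PP(x\text{ is resonant})\le(M')^2 .
\end{equation}

Suppose that $H$ belongs to the event in Lemma \ref{lower}, and put $d=\langle x\rangle^q|u^0(x)|$. Then $\varepsilon\langle x\rangle^qa_x\le d\le M$. The numbers $v$ with $d/2\le1+vg\le d$ form an interval of length at least $d/(2M)$, contained in $\{|v|\le M(1+M)\}$. For such $v$, the vector
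\[
u'=u^0-\frac{v\,u^0(x)}{1+vg}\,u^x
\]
solves $(H+v\chi_{\{x\}}-E)u'=\delta_0$. It satisfies $\langle x\rangle^q|u'(x)|=d/(1+vg)\in[1,2]$. Since $\langle y\rangle\le\langle x\rangle\langle y-x\rangle$, it also satisfies
\[
\|\langle X\rangle^qu'\|\le M+2|v|M\le M' .
\]

Replace $V_x$ by an independent copy $V_x'$. This does not change the law of $H$. If $v=V_x'-V_x$ lies in the interval above, then $x$ is almost surely resonant for the new operator. We have $|V_x|\le M$, and the Gaussian density is bounded below on compact sets. Together with Lemma \ref{lower}, this gives
\[
\PP(x\text{ is resonant})\ge c_1\langle x\rangle^qa_x\qquad\text{for all large }x,
\]
with $c_1>0$ independent of $x$. By \eqref{div}, this contradicts \eqref{count}. So \eqref{goal} holds, and Theorem \ref{prbm} is proved. \qed

\appendix
\section{Proof of essential self-adjointness}

In all cases considered, the rows of $H$ are almost surely square summable. Suppose that $u\in\ell^2(\Z)$ and $Hu=\pm iu$ pointwise. We must show that $u=0$. For a real, compactly supported function $f\ge0$,
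\begin{equation}\label{comm}
2\sum_xf(x)|u(x)|^2=\big|\langle u,[f,H]u\rangle\big| .
\end{equation}

Under (A), take $f=\chi_{[-L,L]}$. The right side of \eqref{comm} is at most
\[
2\|(1-f)Af\|_2\,\|u\|\,\|(1-f)u\|.
\]
Since $\E\|(1-f)Af\|_2^2\le C$, Fatou's lemma shows that almost surely the first norm stays bounded along a sequence $L\to\infty$. Hence $u=0$.

Now let $H$ be a power-law random band matrix with $1/2<s\le1$. Let $f$ equal $1$ on $[-L,L]$, vanish outside $[-2L,2L]$, and be linear in between. The matrix $Q=i[f,H]$ is Hermitian, centered and Gaussian. The matrix $\E Q^2$ is diagonal, with entries
\[
\sum_ya_{|x-y|}^2(f(x)-f(y))^2\le CL\max(L,|x|)^{-2s}.
\]
The noncommutative Khintchine inequality \cite{LP} states that $\E\tr Q^{2k}\le C_k\tr(\E Q^2)^k$ for finite centered Gaussian Hermitian matrices. Applying it to the finite sections of $Q$, we get $\E\|Q\|^{2k}\le C_k'L^{1+k(1-2s)}$. This tends to zero as $L\to\infty$ if $k$ is large. Thus almost surely $\|Q\|\to0$ along a subsequence, and \eqref{comm} again gives $u=0$. \qed

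\end{document}
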